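\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newdefinition{rema}{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{On the blow-up rate and the Liouville property for quasilinear heat equations with a subcritical source}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions of the porous medium equation and of the parabolic $q$-Laplace equation with a source behaving like $u^p$, in the whole Sobolev subcritical range and without any symmetry. In place of the Giga--Kohn monotonicity formula, which has no known analogue here, we use a localized energy whose error terms are absorbed by its own dissipation. This gives a universal pointwise bound. We deduce that there are no nontrivial entire solutions, and that blow-up is never faster than for the associated ODE. The upper bound on $p$ in the Liouville theorem is optimal. Positive solutions of the fast diffusion equation are also treated.
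\end{abstract}

\maketitle

\section{Introduction}
This paper deals with nonnegative solutions of
\begin{equation}\label{eq:main}
u_t=\dv\big(|\nabla u^m|^{q-2}\nabla u^m\big)+f(u)
\end{equation}
in space dimension $n\ge1$, where
\begin{equation}\label{eq:f}
f\in C([0,\infty)),\qquad \lim_{s\to\infty}s^{-p}f(s)=1.
\end{equation}
The exponent $p$ is superlinear and Sobolev subcritical:
\begin{equation}\label{eq:range}
\max\{1,m(q-1)\}<p,\qquad (n-q)(p+m)<nqm.
\end{equation}
We consider three classical cases. Put $p_S=\frac{n+2}{(n-2)_+}$ and $q^*=\frac{nq}{(n-q)_+}$.
\begin{itemize}
\item[(P)] \emph{Porous medium}: $q=2$, $m\ge1$. Then \eqref{eq:range} reads $m<p<mp_S$.
\item[(F)] \emph{Fast diffusion}: $q=2$, $\frac13\le m<1$, $f\ge0$. Then \eqref{eq:range} reads $1<p<mp_S$.
\item[(L)] \emph{$q$-Laplacian}: $m=1$, $q>1$. Then \eqref{eq:range} reads $\max\{1,q-1\}<p<q^*-1$.
\end{itemize}

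To include Dirichlet conditions, we fix an open set $\Omega\subset\R^n$. In case (P), it is $\R^n$, a half-space, or a domain with compact $C^1$ boundary. In cases (F) and (L), it is $\R^n$. Given an open set $O\subset\R^{n+1}$, a \emph{solution in $O$} is a continuous function $u:O\to[0,\infty)$ which vanishes outside $\Omega\times\R$, satisfies \eqref{eq:main} in the sense of distributions in $O\cap(\Omega\times\R)$, and has the following further properties:
\begin{itemize}
\item in case (P), $\nabla u^m\in L^2_{loc}(O)$;
\item in case (F), $\nabla u^m\in L^2_{loc}(O)$ and $u>0$;
\item in case (L), $\nabla u$ is continuous, as it is for any locally bounded weak solution (see \cite{DB}).
\end{itemize}
The Cauchy problem corresponds to $O=\R^n\times(0,T)$. So does the Dirichlet problem in $\Omega$, after extension by zero. Nothing is assumed at $t=0$ or as $|x|\to\infty$.

Suppose that $f(u)=u^p$ and that a solution starting from bounded data blows up at time $T$. Comparison with the ODE $y'=y^p$ gives $\|u(t)\|_{L^\infty}\ge((p-1)(T-t))^{-\frac1{p-1}}$. The first question is whether the opposite inequality
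\begin{equation}\label{eq:typeI}
\|u(t)\|_{L^\infty}\le C(T-t)^{-\frac1{p-1}}
\end{equation}
holds near $T$. The second, closely related one is the \emph{Liouville property}: is $0$ the only solution in $\R^n\times\R$?

When $(m,q)=(1,2)$, both answers are known. Estimate \eqref{eq:typeI} is due to Giga and Kohn \cite{GK}, and to Giga, Matsui and Sasayama \cite{GMS} for solutions of any sign. The Liouville property was proved by Bidaut-V\'eron \cite{BV} in a smaller range, and by Quittner \cite{Q} for all $p<p_S$. It implies universal bounds, by the work of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. Guo, Ouyang and Xie \cite{GOX} recently extended Quittner's theorem to the fully fractional heat operator. The proofs in \cite{GK,GMS,Q} rest on the monotonicity of a Gaussian energy in similarity variables.

When $(m,q)\ne(1,2)$, the drift term created by similarity variables can no longer be merged with the diffusion, and this monotonicity is lost. One-dimensional and radial solutions can still be studied by counting intersections, see \cite{SGKM}. In this way, Souplet \cite{S} proved the Liouville property in case (P) for bounded \emph{radial} solutions and all $m<p<mp_S$. Ammar and Souplet \cite{AS} derived universal bounds for radial solutions in that range, and for nonradial solutions in a smaller one. For doubly nonlinear diffusions, universal bounds in a range of Fujita type are due to Andreucci and Tedeev \cite{AT}. To our knowledge, in dimension $n\ge2$ neither question has been settled up to the Sobolev exponent without symmetry.

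Our argument shares one feature with the way Nguyen \cite{N}, following Hamza and Zaag \cite{HZ}, handles strong perturbations of the semilinear equation. The natural energy is then not monotone: its derivative is minus the dissipation, plus an error controlled by an integral of a power of the solution. Nguyen bounds this integral by a fraction of the dissipation, up to terms that can be integrated. The resulting control of the dissipation gives the blow-up rate.

We work in the original variables, with a cut-off function $\zeta$ playing the role of the perturbation. Consider
\begin{equation}\label{eq:E}
\mathcal E_\zeta[u](t)=\int_{\R^n}\Big(\frac1q|\nabla u^m|^q-F(u)\Big)\zeta^4dx,\qquad F(u)=\int_0^{u^m}f(s^{1/m})\,ds.
\end{equation}
For $\zeta\equiv1$ this is formally a Lyapunov functional, and its dissipation is a constant multiple of
\begin{equation}\label{eq:mu}
d\mu=\big|\partial_tu^{\frac{m+1}2}\big|^2dx\,dt.
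\end{equation}
We show that the errors due to $\zeta$ can be absorbed by $\mu$. Write $Q_R=B_R(0)\times(-R,R)$. In all statements, we are in one of the cases (P), (F), (L), conditions \eqref{eq:f} and \eqref{eq:range} hold, and $C$ depends only on $n,m,q,p,f,\Omega$.

\begin{theo}[\textbf{Universal bound on the dissipation}]\label{th:diss}
Every solution in $Q_3$ satisfies $\mu(Q_1)\le C$.
\end{theo}

To pass to pointwise bounds, set
$$a=\frac{p-m(q-1)}q,\qquad b=p-1,$$
and
$$M=u\quad\text{in cases (P), (F)},\qquad M=\max\big\{u,|\nabla u|^{\frac q{p+1}}\big\}\quad\text{in case (L)}.$$
For $z=(x,t)\in O$, let $\varrho(z)\in(0,\infty]$ be the supremum of those $r>0$ for which $B_{r^a}(x)\times(t-r^b,t+r^b)\subset O$.

\begin{theo}[\textbf{Universal pointwise estimate}]\label{th:univ}
Every solution in an open set $O$ satisfies
\begin{equation}\label{eq:univ}
M(z)\le C\Big(1+\frac1{\varrho(z)}\Big),\qquad z\in O.
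\end{equation}
If $f(u)=u^p$ and $\Omega$ is $\R^n$ or a half-space, then $M(z)\le C/\varrho(z)$.
\end{theo}

This answers both questions.

\begin{theo}[\textbf{Liouville theorem}]\label{th:liou}
Let $f(u)=u^p$ and let $\Omega$ be $\R^n$ or, in case (P), a half-space. In cases (P) and (L), the only solution in $\R^n\times\R$, bounded or not, is $u\equiv0$. In case (F), there is no positive solution in $\R^n\times\R$.
\end{theo}

\begin{theo}[\textbf{Blow-up rate}]\label{th:rate}
Let $0<T\le\infty$. Every solution in $\R^n\times(0,T)$ satisfies
\begin{equation}\label{eq:rate}
\|M(\cdot,t)\|_{L^\infty}\le C\Big(1+t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\Big),\qquad 0<t<T,
\end{equation}
where the last term is $0$ if $T=\infty$. In particular, \eqref{eq:typeI} holds near the blow-up time with a universal constant. If $f(u)=u^p$ and $\Omega$ is $\R^n$ or a half-space, the term $1$ can be removed.
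\end{theo}

\begin{rema}
The upper bound on $p$ is sharp in Theorems \ref{th:univ}, \ref{th:liou} and \ref{th:rate}. Indeed, if $n>q$ and $(n-q)(p+m)\ge nqm$, the equation with $f(u)=u^p$ has bounded positive steady states in $\R^n$ (see \cite{SZ}), and their rescalings have arbitrarily large supremum. For $(m,q)=(1,2)$, even \eqref{eq:typeI} with a constant depending on $u$ fails in $\R^n$ for every $p>p_S$, by a recent result of Quittner and Souplet \cite{QS26}.
\end{rema}

\begin{rema}
Two points distinguish our situation from that of \cite{N}. The error carries no small factor. Moreover, when $m>1$ or $q>2$, it is of higher order than the energy, so that no combination of the usual integral identities is known to absorb it. Our main step is a weak type inequality, \eqref{eq:weak} below, which bounds the measure of $\{M\ge\lambda\}$ by the dissipation.

Its ingredients have a history. Rescaling at points of small dissipation to obtain a steady state goes back to Giga \cite{G}. The choice of points by doubling comes from \cite{Hu,PQS}. Quittner \cite{Q} combined these tools with a covering argument and the Gaussian energy. For $(m,q)=(1,2)$, our argument gives another proof of his theorem, which does not use that energy.
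\end{rema}

\begin{rema}
We do not treat solutions that change sign, nor the case where $m\ne1$ and $q\ne2$ simultaneously. The condition $m\ge\frac13$ in (F) is a real restriction only for $n\le3$, since \eqref{eq:range} forces $m>\frac{n-2}{n+2}$.
\end{rema}

Section \ref{sec:diss} contains the absorption argument and the proof of Theorem \ref{th:diss}. Theorems \ref{th:univ}, \ref{th:liou} and \ref{th:rate} are deduced in Section \ref{sec:cons}. The localized energy inequality is justified for weak solutions in the two appendices.

\section{A localized energy and its dissipation}\label{sec:diss}
We first record the scaling of the problem. We then reduce Theorem \ref{th:diss} to an absorption inequality, and reduce that inequality to the fact that every high peak of the solution dissipates energy. This fact is proved last.

\subsection{Scaling}
Set
$$d=\min\{a,b\},\qquad \sigma=2p+m-1,\qquad \alpha=\sigma-na-b,\qquad \gamma=\sigma-\min\{b,2a\}.$$
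Condition \eqref{eq:range} says exactly that $a$, $b$ and $\alpha$ are positive. Thus
\begin{equation}\label{eq:exp}
\alpha>0\qquad\text{and}\qquad \gamma=\max\Big\{p+m,\ m-1+\frac{2(p+m)(q-1)}q\Big\}<\sigma.
\end{equation}
For $z_0=(x_0,t_0)$ and $\lambda,L>0$, define
$$Q(z_0,\lambda,L)=B_{L\lambda^{-a}}(x_0)\times(t_0-L\lambda^{-b},t_0+L\lambda^{-b}),$$
$$u^{z_0,\lambda}(x,t)=\lambda^{-1}u(x_0+\lambda^{-a}x,\,t_0+\lambda^{-b}t).$$
The function $u^{z_0,\lambda}$ solves the problem in which $f$ and $\Omega$ are replaced by
$$f_\lambda(s)=\lambda^{-p}f(\lambda s)\qquad\text{and}\qquad\lambda^a(\Omega-x_0).$$
Under this change of variables, $M$ is divided by $\lambda$, and
\begin{equation}\label{eq:scal}
\mu[u]\big(Q(z_0,\lambda,L)\big)=\lambda^\alpha\,\mu[u^{z_0,\lambda}](Q_L).
\end{equation}

Let $\mathcal S$ be the class of all solutions, in any open set, of these rescaled problems with $\lambda\ge1$ and $x_0\in\R^n$. It contains the solutions of the original problem and is stable under rescaling by factors $\lambda\ge1$. By \eqref{eq:f},
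\begin{equation}\label{eq:flam}
|f_\lambda(s)|\le C(1+s^p)\ \text{ for }\lambda\ge1,\qquad f_\lambda(s)\to s^p\ \text{ locally uniformly as }\lambda\to\infty.
\end{equation}
All constants below are uniform over $\mathcal S$.

\subsection{The bound on the dissipation}
Differentiating \eqref{eq:E} and integrating in time leads to our first lemma. It is proved in the appendices.

\begin{lemm}[\textbf{Localized energy inequality}]\label{le:energy}
Let $u\in\mathcal S$ be a solution in $O$. Then $\partial_tu^{\frac{m+1}2}\in L^2_{loc}(O)$. If $R>0$, $0<\delta\le1$ and $\overline{Q_{R+\delta}}\subset O$, then
\begin{equation}\label{eq:energy}
\mu(Q_R)\le C\delta^{-4}\iint_{Q_{R+\delta}}(1+M^\gamma).
\end{equation}
In cases (P) and (F), the same bound holds for $\iint_{Q_R}|\nabla u^m|^2$.
\end{lemm}

The second lemma bounds the right-hand side by the dissipation.

\begin{lemm}[\textbf{Absorption of the error}]\label{le:abs}
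There is $K_0\ge1$ with the following property. Let $u\in\mathcal S$ be a solution in $Q_3$, and let $1\le R<R+\delta\le2$. Then, for every $\lambda\ge K_0\delta^{-1/d}$,
\begin{equation}\label{eq:abs}
\iint_{Q_R}(1+M^\gamma)\le C\lambda^\gamma+C\lambda^{\gamma-\sigma}\mu(Q_{R+\delta}).
\end{equation}
\end{lemm}

\begin{proof}[\textbf{Proof of Theorem \ref{th:diss}, given Lemmas \ref{le:energy} and \ref{le:abs}}]
We prove the bound for every $u\in\mathcal S$ that is a solution in $Q_3$. If $1\le R<R+2\delta\le2$ and $\lambda\ge K_0\delta^{-1/d}$, the two lemmas give
$$\mu(Q_R)\le C_1\delta^{-4}\big(\lambda^\gamma+\lambda^{\gamma-\sigma}\mu(Q_{R+2\delta})\big).$$
Put $\nu=\max\{\frac1d,\frac4{\sigma-\gamma}\}$ and $N=4+\nu\gamma$. Since $\gamma<\sigma$, we can fix $K\ge K_0$ such that $C_1K^{\gamma-\sigma}\le2^{-N-1}$. Taking $\lambda=K\delta^{-\nu}$, we obtain
$$\mu(Q_R)\le2^{-N-1}\mu(Q_{R+2\delta})+C\delta^{-N}.$$
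Apply this with $R=R_j=2-2^{-j}$ and $\delta=2^{-j-2}$, so that $R+2\delta=R_{j+1}$. After $J$ steps,
$$\mu(Q_1)\le2^{-(N+1)J}\mu(Q_2)+C\sum_{j=0}^{J-1}2^{-(N+1)j}2^{Nj}.$$
By Lemma \ref{le:energy}, $\mu(Q_2)$ is finite. Letting $J\to\infty$ gives $\mu(Q_1)\le C$.
\end{proof}

\subsection{A weak type inequality}
Lemma \ref{le:abs} comes from the following statement, whose proof is postponed to the next subsection.

\begin{prop}[\textbf{High peaks dissipate energy}]\label{pr:peak}
There exist $L,\Lambda\ge1$ and $\varepsilon>0$ with the following property. Let $u\in\mathcal S$ be a solution in $Q(z,\lambda,L)$, where $\lambda\ge\Lambda$. If $M(z)=\lambda$ and $M\le2\lambda$ in $Q(z,\lambda,L)$, then
$$\mu\big(Q(z,\lambda,L)\big)\ge\varepsilon\lambda^\alpha.$$
\end{prop}

Because $\alpha>0$, higher peaks dissipate more. This allows us to drop the upper bound on $M$. Set $L'=L/(1-2^{-d})$.

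\begin{lemm}\label{le:doub}
Let $u\in\mathcal S$ be a solution in $O$. If $M(z)\ge\lambda\ge\Lambda$ and $\overline{Q(z,\lambda,L')}\subset O$, then
\begin{equation}\label{eq:doub}
\mu\big(Q(z,\lambda,L')\big)\ge\varepsilon\lambda^\alpha.
\end{equation}
\end{lemm}

\begin{proof}
Start from $z_0=z$. Given $z_j$, put $\lambda_j=M(z_j)$. If $M\le2\lambda_j$ in $Q(z_j,\lambda_j,L)$, stop. Otherwise, choose $z_{j+1}$ in that cylinder with $M(z_{j+1})>2\lambda_j$.

We have $\lambda_j\ge2^j\lambda$. The sums $\sum_iL\lambda_i^{-a}$ and $\sum_iL\lambda_i^{-b}$ are therefore at most $L'\lambda^{-a}$ and $L'\lambda^{-b}$. Hence every cylinder $Q(z_j,\lambda_j,L)$ lies in $Q(z,\lambda,L')$. Since $M$ is bounded there, the process stops at some index $j$. Proposition \ref{pr:peak} then gives
$$\mu\big(Q(z,\lambda,L')\big)\ge\mu\big(Q(z_j,\lambda_j,L)\big)\ge\varepsilon\lambda_j^\alpha\ge\varepsilon\lambda^\alpha.\qedhere$$
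\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{le:abs}}]
Take $K_0=\max\{\Lambda,(L')^{1/d}\}$ and let $\lambda\ge K_0\delta^{-1/d}$. Then $\lambda\ge\Lambda$, and $Q(z,\lambda,L')\subset Q_{R+\delta}$ for all $z\in Q_R$.

Let $A_\lambda=\{z\in Q_R:M(z)\ge\lambda\}$. Choose a maximal family of points $z_1,\dots,z_J\in A_\lambda$ such that the cylinders $Q(z_i,\lambda,L')$ are pairwise disjoint. By \eqref{eq:doub},
$$J\varepsilon\lambda^\alpha\le\mu(Q_{R+\delta}).$$
By maximality, the cylinders $Q(z_i,\lambda,2L')$ cover $A_\lambda$. Each of them has measure $C\lambda^{-na-b}$. As $\alpha+na+b=\sigma$, we arrive at
\begin{equation}\label{eq:weak}
|A_\lambda|\le C\lambda^{-\sigma}\mu(Q_{R+\delta})\qquad\text{for all }\lambda\ge K_0\delta^{-1/d}.
\end{equation}
Since $\gamma<\sigma$, it follows that
$$\iint_{Q_R}M^\gamma\le|Q_2|\lambda^\gamma+\gamma\int_\lambda^\infty s^{\gamma-1}|A_s|\,ds\le C\lambda^\gamma+C\lambda^{\gamma-\sigma}\mu(Q_{R+\delta}).$$
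This proves \eqref{eq:abs}, because $\lambda\ge1$.
\end{proof}

\subsection{Dissipation at a peak}
The proof of Proposition \ref{pr:peak} uses four known results. The first two are elliptic Liouville theorems, and the last two are regularity estimates.

\begin{itemize}
\item[(E1)] (Gidas and Spruck \cite{GS1,GS2}; see \cite[Section 8]{QS}.) Let $1<r<p_S$. A nonnegative classical solution of $-\Delta V=V^r$ in $\R^n$, or in a half-space with zero boundary values, vanishes identically.
\item[(E2)] (Serrin and Zou \cite{SZ}.) Let $q>1$ and $q-1<p<q^*-1$. A nonnegative $C^1$ weak solution of $-\dv(|\nabla U|^{q-2}\nabla U)=U^p$ in $\R^n$ vanishes identically.
\item[(R1)] (Moser \cite{Mo}.) Let $w\ge0$ be a continuous $H^1$ function on $P_\rho=B_\rho(0)\times(-\rho^2,\rho^2)$. Suppose that $w_t-\dv(A\nabla w)\le K$ weakly, with $A$ measurable and $K^{-1}\le A\le K$. Then
$$w(0,0)\le C(n,K)\big(\rho^{-\frac{n+2}2}\|w\|_{L^2(P_\rho)}+\rho^2\big).$$
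(Apply the local bound for subsolutions to $(w-K(t+\rho^2))_+$.)
\item[(R2)] (DiBenedetto and Friedman \cite{DF}; see \cite[Chapters III, IV and IX]{DB}.) Let $q>\max\{1,\frac{2n}{n+2}\}$. Let $u$ be a weak solution of $u_t-\dv(|\nabla u|^{q-2}\nabla u)=G$ in $Q_2$, with $|u|+|\nabla u|+|G|\le K$. Then $u$ and $\nabla u$ have a modulus of continuity in $Q_1$ that depends only on $n$, $q$ and $K$.
\end{itemize}
In case (L), the condition on $q$ in (R2) follows from $2<p+1<q^*$.

\begin{proof}[\textbf{Proof of Proposition \ref{pr:peak}}]
Suppose that the statement fails with $L=\Lambda=1/\varepsilon=k$, for every integer $k\ge1$. After rescaling and using \eqref{eq:scal}, we obtain solutions $u_k\in\mathcal S$ in $Q_k$ such that
\begin{equation}\label{eq:seq}
M_k(0,0)=1,\qquad M_k\le2\ \text{ in }Q_k,\qquad\iint_{Q_k}\big|\partial_tu_k^{\frac{m+1}2}\big|^2\le\frac1k.
\end{equation}
The source and the domain for $u_k$ are $f_{\lambda_k}$ and $\Omega_k=\lambda_k^a(\Omega-x_k)$, with $\lambda_k\to\infty$. We pass to subsequences without further mention.

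\medskip
\noindent\emph{Case (L).} By \eqref{eq:flam}, \eqref{eq:seq} and (R2), $u_k\to U$ and $\nabla u_k\to\nabla U$ locally uniformly in $\R^{n+1}$. The last condition in \eqref{eq:seq} shows that $U$ does not depend on $t$. So $U\ge0$ is a $C^1$ weak solution of $-\dv(|\nabla U|^{q-2}\nabla U)=U^p$, and $U\equiv0$ by (E2). This contradicts $M_k(0,0)=1$.

\medskip
\noindent\emph{Cases (P) and (F).} We first show that $u_k\to0$ in $L^2_{loc}$. By Lemma \ref{le:energy}, $\nabla u_k^m$ is bounded in $L^2_{loc}$. Let $\theta=\max\{m,\frac{m+1}2\}$. As $0\le u_k\le2$, the function $u_k^\theta$ is a uniformly Lipschitz function of $u_k^m$, and also of $u_k^{(m+1)/2}$. Hence $u_k^\theta$ is bounded in $H^1_{loc}(\R^{n+1})$, and $\partial_tu_k^\theta\to0$ in $L^2_{loc}$. By Rellich's theorem, $u_k\to U$ almost everywhere, where $0\le U\le2$ and $U$ is independent of $t$. Moreover, $V=U^m$ belongs to $H^1_{loc}(\R^n)$, and $\nabla u_k^m\rightharpoonup\nabla V$ in $L^2_{loc}$.

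By the assumption on $\Omega$, the sets $\Omega_k$ converge to a set $\Omega_\infty$ which is $\R^n$, a half-space, or empty. This means that each compact subset of $\Omega_\infty$ lies in $\Omega_k$ for large $k$, and each compact set disjoint from $\overline{\Omega_\infty}$ is disjoint from $\Omega_k$ for large $k$. Passing to the limit with the help of \eqref{eq:flam}, we get
$$-\Delta V=V^{p/m}\ \text{ in }\Omega_\infty,\qquad V=0\ \text{ a.e. outside }\Omega_\infty.$$
Since $V$ is bounded and lies in $H^1_{loc}(\R^n)$, it is a classical solution in $\Omega_\infty$ with zero boundary values. As $1<p/m<p_S$, (E1) gives $V\equiv0$. Thus $u_k\to0$ in $L^2_{loc}$.

It remains to contradict $u_k(0,0)=1$. Put
$$w_k=(u_k-\tfrac12)_+,\qquad A_k=m\max\{u_k,\tfrac12\}^{m-1}.$$
The function $w_k$ is continuous and lies in $H^1_{loc}$, and $A_k$ is bounded above and below uniformly in $k$. The open set $\{u_k>\frac14\}$ is contained in $\Omega_k\times\R$, and $u_k$ is of class $H^1_{loc}$ there. We may therefore test the equation with $\varphi\min\{1,w_k/\eta\}$, where $0\le\varphi\in C_c^\infty(Q_k)$ and $\eta>0$. The term in which the gradient falls on $\min\{1,w_k/\eta\}$ is nonnegative. Dropping it and letting $\eta\to0$, we find
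$$\partial_tw_k-\dv(A_k\nabla w_k)\le C\qquad\text{weakly in }Q_k.$$
By (R1), for each $\rho\in(0,1)$,
$$\tfrac12=w_k(0,0)\le C\rho^{-\frac{n+2}2}\|u_k\|_{L^2(P_\rho)}+C\rho^2.$$
Letting first $k\to\infty$ and then $\rho\to0$ gives a contradiction.
\end{proof}

This completes the proofs of Lemma \ref{le:abs} and Theorem \ref{th:diss}.

\section{Universal bounds, Liouville theorem and blow-up rate}\label{sec:cons}
The three remaining theorems follow by rescaling from one estimate at unit scale.

\begin{prop}\label{pr:unit}
If $u\in\mathcal S$ is a solution in $Q_3$, then $M(0,0)\le C$.
\end{prop}

\begin{proof}
Put $\lambda=M(0,0)$. We may assume that $\lambda\ge K_0=\max\{\Lambda,(L')^{1/d}\}$. Then $Q(0,\lambda,L')\subset Q_1$. Lemma \ref{le:doub} and Theorem \ref{th:diss}, which was proved for the whole class $\mathcal S$, give
$$\varepsilon\lambda^\alpha\le\mu(Q_1)\le C.$$
Since $\alpha>0$, this bounds $\lambda$.
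\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:univ}}]
Let $z\in O$, and let $\lambda>0$ satisfy $\lambda\ge3^{1/d}/\varrho(z)$. Then $Q(z,\lambda,3)\subset O$, so that $u^{z,\lambda}$ is a solution in $Q_3$. If also $\lambda\ge1$, then $u^{z,\lambda}\in\mathcal S$, and Proposition \ref{pr:unit} gives $M(z)\le C\lambda$. The choice $\lambda=\max\{1,3^{1/d}/\varrho(z)\}$ proves \eqref{eq:univ}.

Now let $f(u)=u^p$, and let $\Omega$ be $\R^n$ or a half-space. Then $f_\lambda=f$, and $\lambda^a(\Omega-x)$ is a translate of $\Omega$, for every $\lambda>0$. So $u^{z,\lambda}\in\mathcal S$ without the condition $\lambda\ge1$. Letting $\lambda$ decrease to $3^{1/d}/\varrho(z)$ gives $M(z)\le C/\varrho(z)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{th:liou} and \ref{th:rate}}]
If $O=\R^n\times\R$, then $\varrho\equiv\infty$, and the second part of Theorem \ref{th:univ} gives $M\equiv0$. If $O=\R^n\times(0,T)$, then $\varrho(x,t)=\min\{t,T-t\}^{\frac1{p-1}}$, and Theorem \ref{th:univ} gives all the assertions of Theorem \ref{th:rate}.
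\end{proof}

\appendix
\section{The energy inequality in cases (P) and (F)}
We prove Lemma \ref{le:energy} in these two cases. Write $v=u^m$ and $g=u^{(m+1)/2}$, and write $f$, $F$, $\Omega$ for the data of the rescaled problem. By \eqref{eq:flam},
$$|f(u)|\le C(1+u^p),\qquad|F(u)|\le C(1+u^{p+m}).$$
Here $\gamma=p+2m-1$ in case (P), and $\gamma=p+m$ in case (F).

A continuous $H^1$ function with compact support in $O$ which vanishes outside $\Omega\times\R$ is an admissible test function, as one sees by truncating it at a small level and mollifying. The same remark applies at a fixed time. Let $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$.

\medskip
\noindent\emph{Step 1: multiplication by $\zeta^4v_t$.} For a function $\phi$ and small $h>0$, set
$$\phi_h(t)=\frac1h\int_t^{t+h}\phi(s)\,ds,\qquad D_h\phi(t)=\frac{\phi(t+h)-\phi(t)}h=\partial_t\phi_h(t).$$
Averaging the equation in time gives $D_hu=\Delta v_h+(f(u))_h$ in $\Omega$. We test this at almost every time with $\zeta^4D_hv$ and integrate:
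\begin{equation}\label{eq:Ih}
\begin{aligned}
I_h:=\iint\zeta^4D_hu\,D_hv={}&\frac12\iint|\nabla v_h|^2\,\partial_t(\zeta^4)\\
&+\iint\zeta^2D_hv\,\big(\zeta^2(f(u))_h-4\zeta\nabla v_h\cdot\nabla\zeta\big).
\end{aligned}
\end{equation}
Near the support of $\zeta$, the function $v$ is a Lipschitz increasing function of $u$. In case (P) this is because $m\ge1$, and in case (F) because $u>0$. Hence $|D_hv|^2\le C'D_hu\,D_hv$, and \eqref{eq:Ih} gives $I_h\le C'(1+I_h^{1/2})$, with $C'$ depending on $u$ and $\zeta$ but not on $h$. So $I_h$ is bounded. By the Cauchy--Schwarz inequality, we also have
$$D_hu\,D_hv\ge c_m|D_hg|^2,\qquad c_m=\frac{4m}{(m+1)^2}.$$
Since $\zeta$ is arbitrary, $v_t$ and $g_t$ belong to $L^2_{loc}(O)$. The chain rule gives
$$v_t=\frac{2m}{m+1}u^{\frac{m-1}2}g_t,\qquad f(u)v_t=\partial_tF(u).$$
Letting $h\to0$ in \eqref{eq:Ih}, we obtain
$$c_m\iint\zeta^4g_t^2\le\iint\Big(\frac12|\nabla v|^2-F(u)\Big)\partial_t(\zeta^4)-4\iint\zeta^3v_t\nabla v\cdot\nabla\zeta.$$
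Now choose $\zeta$ equal to $1$ on $Q_R$ and to $0$ outside $Q_{R+\delta}$, with $|\zeta_t|+|\nabla\zeta|\le C/\delta$. Young's inequality yields
\begin{equation}\label{eq:first}
\iint\zeta^4g_t^2\le C\delta^{-2}\iint\zeta^2(1+u^{m-1})|\nabla v|^2+C\delta^{-1}\iint_{Q_{R+\delta}}(1+u^{p+m}).
\end{equation}

\medskip
\noindent\emph{Step 2: multiplication by $\zeta^2u^k$.} Let $k\ge m$ or, in case (F), $k=-m$. By Step 1, $v\in H^1_{loc}(O)$, and $u^k$ is locally a Lipschitz function of $v$. So $\zeta^2u^k$ is an admissible test function, and
\begin{equation}\label{eq:second}
\begin{aligned}
\frac km\iint\zeta^2u^{k-m}|\nabla v|^2={}&\frac2{k+1}\iint u^{k+1}\zeta\zeta_t\\
&-2\iint\zeta u^k\nabla v\cdot\nabla\zeta+\iint\zeta^2f(u)u^k.
\end{aligned}
\end{equation}
For $k\ge m$, Young's inequality gives
\begin{equation}\label{eq:cacc}
\iint\zeta^2u^{k-m}|\nabla v|^2\le C\delta^{-2}\iint_{Q_{R+\delta}}\big(u^{k+1}+u^{k+m}+(1+u^p)u^k\big).
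\end{equation}
With $k=m$, all the exponents on the right are at most $p+m\le\gamma$. This proves the last assertion of Lemma \ref{le:energy}.

In case (P), we also use \eqref{eq:cacc} with $k=2m-1$. The exponents on the right are then at most $p+2m-1=\gamma$.

In case (F), we use \eqref{eq:second} with $k=-m$. After changing signs, the source term is nonpositive because $f\ge0$. Hence
$$\iint\zeta^2u^{-2m}|\nabla v|^2\le C\delta^{-2}\iint_{Q_{R+\delta}}(1+u^{1-m}).$$
Here $1-m\le\gamma$, and $u^{m-1}\le1+u^{-2m}$ because $\frac13\le m<1$.

In both cases, we conclude that
$$\iint\zeta^2(1+u^{m-1})|\nabla v|^2\le C\delta^{-2}\iint_{Q_{R+\delta}}(1+u^\gamma).$$
Inserting this in \eqref{eq:first} proves \eqref{eq:energy}.\qed

\section{The energy inequality in case (L)}
Let $\overline{Q_{R+\delta}}\subset O$, and take $\zeta$ as in \eqref{eq:first}. Put $W(\xi)=|\xi|^q/q$, $X=DW(\nabla u)$ and $t_*=-(R+\delta)$. For $h>0$, define the exponential mollification $u^h$ on $\overline{Q_{R+\delta}}$ by
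$$h\,\partial_tu^h+u^h=u,\qquad u^h(\cdot,t_*)=u(\cdot,t_*).$$
Then $u^h\to u$ and $\nabla u^h\to\nabla u$ uniformly as $h\to0$. The function $\psi=\partial_tu^h=(u-u^h)/h$ is continuous, as is its spatial gradient, and
$$h\psi_t+\psi=\dv X+f(u)$$
in the sense of distributions. We multiply this equation by $\zeta^2\psi$ and integrate. This is justified by first mollifying in $x$, which makes $\psi$ of class $C^1$ in $t$. Since $h\psi=u-u^h$, the result is
$$\iint\zeta^2\psi^2=-\iint\zeta^2X\cdot\nabla\psi+\iint\zeta\psi\,\big((u-u^h)\zeta_t-2X\cdot\nabla\zeta+\zeta f(u)\big).$$
By the monotonicity of $DW$,
$$X\cdot\nabla\psi\ge DW(\nabla u^h)\cdot\nabla\psi=\partial_tW(\nabla u^h).$$
Therefore
$$\iint\zeta^2\psi^2\le\iint W(\nabla u^h)\,\partial_t(\zeta^2)+\iint\zeta\psi\,\big((u-u^h)\zeta_t-2X\cdot\nabla\zeta+\zeta f(u)\big).$$
So $\zeta\psi$ is bounded in $L^2$ as $h\to0$, and it converges weakly to $\zeta u_t$. The argument applies around any point of $O$, so $u_t\in L^2_{loc}(O)$ and $f(u)u_t=\partial_tF(u)$. In the limit,
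$$\iint\zeta^2u_t^2\le\iint\big(W(\nabla u)-F(u)\big)\partial_t(\zeta^2)-2\iint\zeta u_t\,X\cdot\nabla\zeta.$$
Young's inequality now gives
$$\mu(Q_R)\le C\delta^{-2}\iint_{Q_{R+\delta}}\big(1+u^{p+1}+|\nabla u|^q+|\nabla u|^{2q-2}\big).$$
Since $u\le M$ and $|\nabla u|\le M^{(p+1)/q}$, the integrand is at most $C(1+M^\gamma)$ by \eqref{eq:exp}. This proves \eqref{eq:energy}.\qed

\end{document}
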